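\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\Prob{\mathbb{P}}
\newcommand\Ent{\mathbf{H}}
\newcommand\Inf{\mathbf{I}}
\newcommand\TC{\mathbf{C}}
\newcommand\spn[2]{\langle #1\rangle_{#2}}

\begin{document}
\title[Multiplicative Hilbert cubes avoiding an interval]{Upper bound for dimension of multiplicative Hilbert cubes whose small dilates avoid an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be a multiplicative Hilbert cube in $\F_p$. We show that if $H$ and a bounded number of prescribed small dilates of $H$ avoid an interval of length $\eps p$, then $H$ has dimension at most $\exp((\log p)^{1/2+\eps})$. It follows that for a fixed base $g$ and every large prime $p$, any $\exp((\log p)^{1/2+\eps})$ consecutive digits within a period of $a/p$ contain every block of a given length. Bourgain's exponential sum estimates give such conclusions at the scale $\exp(C\log p/\log\log p)$.
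\end{abstract}

\maketitle

\section{Introduction}

A subset of the prime field $\F_p$ with multiplicative structure is expected to meet every long interval, even if the set is very small. In this paper we study this question for multiplicative Hilbert cubes, a class which includes geometric progressions and cosets of subgroups.

\begin{definition}[Multiplicative Hilbert cubes]
Given $a_0\in\F_p^\times$ and distinct $a_1,\dots,a_d\in\F_p^\times$, the set
$$ \mathcal H^\times(a_0;a_1,\dots,a_d):=\Big\{a_0\prod_{i\in A}a_i \colon A\subset\{1,\dots,d\}\Big\} $$
is called a multiplicative Hilbert cube of dimension $d$.
\end{definition}

We write $u\cdot H$ for the dilate $\{ux\colon x\in H\}$. Our main result is the following.

\begin{theorem}\label{thm:main}
For any $0<\eps<1/10$ there is $C>0$ such that the following holds for all sufficiently large primes $p$. Let $g$ be an integer with $2\le g\le(\log p)^{\eps/40}$, and let $I\subset\F_p$ be an interval of length at least $\eps p$. Let $H$ be a multiplicative Hilbert cube of dimension $d$ such that $g^i\cdot H$ is disjoint from $I$ whenever $1\le g^i\le(\log p)^C$. Then
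$$ d\le\exp\big((\log p)^{1/2+\eps}\big). $$
\end{theorem}

The generators of $H$ are arbitrary. The hypothesis involves $O_\eps(\log\log p)$ dilates when $g=2$, and only $O_\eps(1)$ dilates when $g$ is at the top of its range.

Alsetri and Shao~\cite[Theorem 1.5]{AS} proved that $d\ll_\eps p^\eps$ for cubes avoiding an interval of length $p^{1-\delta(\eps)}$. They used the multilinear exponential sum estimate of Bourgain~\cite{Bou}, which builds on~\cite{BGK}. Its saving decays exponentially in the number of variables, so that even for subgroups this approach stops at size $\exp(C\log p/\log\log p)$. We know of no published result that finds an element in every interval of length $\eps p$ below that size, for all primes, even for the powers of $2$. For the powers of a fixed integer the dilates in Theorem~\ref{thm:main} cost nothing.

\begin{corollary}\label{cor:digits}
Fix an integer $g\ge2$ and $0<\eps<1/10$. Let $p$ be a sufficiently large prime, and suppose that $g$ has order at least $n=\lceil\exp((\log p)^{1/2+\eps})\rceil$ modulo $p$. Then for every $a\in\F_p^\times$, the progression $a,ag,\dots,ag^{n-1}$ meets every interval of length at least $\eps p$.
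\end{corollary}

\begin{proof}
Let $d=\lfloor\exp((\log p)^{1/2+\eps/2})\rfloor+1$. The cube $H=\mathcal H^\times(a;g,g^2,\dots,g^d)$ consists of the elements $ag^j$ with $0\le j\le d(d+1)/2$. So the progression contains $g^i\cdot H$ for all $0\le i\le\log p$, and we apply Theorem~\ref{thm:main} with $\eps/2$.
\end{proof}

Thus every digit block of a fixed length occurs among any $n$ consecutive base $g$ digits of $a/p$, unless the period is shorter than $n$. In particular, a fraction $a/p$ in the middle-third Cantor set has period at most $\exp((\log p)^{1/2+o(1)})$; see~\cite{Shp} for the arithmetic of such fractions. For comparison, Korobov's classical range~\cite{Kor} for the digits of $a/q$ is $\exp((\log q)^{2/3+\eps})$. It gives equidistribution, but it requires $q$ to be composed of a fixed set of primes.

Without small dilates, we can show that almost every translate of the cube in $\F_p^\times$ meets all long intervals, with a power saving in the exceptional set.

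\begin{theorem}\label{thm:most}
For any $0<\eps<1/10$ there is $\delta>0$ such that the following holds for all sufficiently large $p$. If $H$ is a multiplicative Hilbert cube of dimension at least $\exp((\log p)^{1/2+\eps})$, then for all but at most $p^{1-\delta}$ elements $u\in\F_p^\times$, the cube $u\cdot H$ meets every interval of length at least $p\exp(-(\log p)^{1/3})$.
\end{theorem}

The proof of Theorem~\ref{thm:main} does not use the sum-product theorem. After finding a geometric progression of length about $\exp((\log p)^{1/2+\eps})$ in $H$, we show that each fairly dense subset of it has a $(\log p)^{20}$-fold signed sumset of size $p^{1-o(1)}$; see Proposition~\ref{prop:sumset}. We deduce that a random linear combination of fewer than $\sqrt{\log p}$ terms of the progression has nearly full entropy; see Proposition~\ref{prop:entropy}. This is applied twice. It first shows that the large spectrum of the progression has size at most $p^{1-\delta}$. It then shows that so small a spectrum is incompatible with avoiding $I$. The dilates are used only in this last step.

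Several ideas come from earlier work. Lemma~\ref{lem:Kon} is a weak form of a theorem of Konyagin~\cite{Kon}, who introduced Dobrowolski's bound into this subject. The use of sunflowers follows Erd\H os and S\'ark\"ozy~\cite{ES}, the pigeonhole argument in Proposition~\ref{prop:drop} follows Croot, Ruzsa and Schoen~\cite{CRS}, and the binary expansions in Lemma~\ref{lem:dilate} follow Bukh~\cite{Buk}. The extremal choice in Lemma~\ref{lem:mix} is in the spirit of~\cite{Pet,GGMT}, and the lemma is a quantitative relative of results on almost invariant subgroups such as~\cite{Wag}. Proposition~\ref{prop:entropy} combines the entropic Balog--Szemer\'edi--Gowers argument~\cite{Tao} with the conditioning device known as pinning, or correlation rounding~\cite{RT}.

We remark that Theorem~\ref{thm:main} does not contain~\cite[Theorem 1.5]{AS}, which allows shorter intervals and needs no dilates. We have not been able to remove the dilates or to prove equidistribution. Nor do we improve the exponent $1/8$ obtained in~\cite{AS} for additive cubes without primitive roots.

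\subsection*{Notation}
From now on $0<\eps<1/10$ is fixed, and $p$ is large in terms of all fixed parameters. Implied constants may depend on $\eps$ only, and $o(1)$ refers to $p\to\infty$. We write $e_p(x)=e^{2\pi ix/p}$, $[n]=\{0,\dots,n-1\}$, and
$$ L=\log p,\qquad N=\lceil\exp(L^{1/2+\eps})\rceil,\qquad m=\lfloor L^{1/2-\eps/4}\rfloor. $$
The letter $h$ denotes an element of $\F_p^\times$ of order at least $N$, and $h^S=\{h^s\colon s\in S\}$. All estimates are uniform in $h$.

\section{Preliminaries}

\subsection{Sumsets}
We write $nB$ for the $n$-fold sumset of $B\subset\F_p$. For $E\subset\F_p$, let $\spn En$ be the set of sums of at most $n$ elements of $E\cup(-E)$, with repetition allowed and the empty sum included. We use three results of Ruzsa on nonempty sets; see~\cite[Chapter 2]{TV} and~\cite{GMR}.
\begin{itemize}
\item (Triangle inequality) $|A-A'|\,|B|\le|A-B|\,|B-A'|$.
\item (Covering lemma) $A$ is covered by at most $|A+B|/|B|$ translates of $B-B$.
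\item (Pl\"unnecke--Ruzsa inequality) If $|A+B_i|\le K_i|A|$ for $1\le i\le r$, then $|B_1+\dots+B_r|\le K_1\cdots K_r|A|$.
\end{itemize}

A set is dissociated if its subset sums are distinct. If $V$ is a maximal dissociated subset of $E$, then $|V|<2L$, and every element of $E$ is a combination of $V$ with coefficients $0,\pm1$. Hence $2^{|V|}\le|\spn E{2L}|$ and $|\spn En|\le(2n+1)^{|V|}$, so that
\begin{equation}\label{eq:growth}
\log|\spn En|\le2\log(2n+1)\log|\spn E{2L}|.
\end{equation}

\begin{definition}
A set $S\subset\Z$ is $\kappa$-dense if it lies among $N$ consecutive integers and $|S|\ge N^{1-\kappa}$. An integer $v$ is popular for such a set if $S\cap(S-v)$ is $3\kappa$-dense.
\end{definition}

Popular integers lie in $(-N,N)$. Since $\sum_v|S\cap(S-v)|=|S|^2$, there are at least $|S|/2$ of them as soon as $N^\kappa\ge4$, which will always be the case.

\subsection{Entropy}
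All random variables take finitely many values. We write $\Ent$ and $\Inf$ for Shannon entropy and mutual information, with natural logarithms. The total correlation
$$ \TC(\xi_1,\dots,\xi_n)=\Ent(\xi_1)+\dots+\Ent(\xi_n)-\Ent(\xi_1,\dots,\xi_n) $$
does not increase when we pass to functions of disjoint groups of the $\xi_i$. For arbitrary $\F_p$-valued $Y,Y',Z$ and nonempty $A\subset\F_p$ we have
\begin{align}
\Ent(Y)&\le\log|A|+L\,\Prob(Y\notin A)+\log2,\label{eq:fano}\\
\Ent(Y)&\le\Ent(Y+Z)+\Inf(Y;Z),\label{eq:mono}\\
\Ent(Y-Y')&\le\Ent(Y+Z)+\Ent(Y'+Z)-\Ent(Z\mid Y,Y').\label{eq:triangle}
\end{align}
The last inequality is submodularity: each of $(Y,Y')$ and $(Y+Z,Y'+Z)$ determines $Y-Y'$, and together they determine $(Y,Y',Z)$.

Next, if $U_1,\dots,U_n$ are functions of a random variable $\zeta$, then
\begin{equation}\label{eq:smooth}
\Ent\Big(\sum_i(Z_i+U_i)\Big)-\Ent\Big(\sum_iZ_i\Big)\le\sum_i\big(\Ent(Z_i+U_i)-\Ent(Z_i)\big)+\TC(\zeta,Z_1,\dots,Z_n).
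\end{equation}
Indeed, the left side is at most $\Inf(\zeta;\sum_i(Z_i+U_i))\le\Inf(\zeta;(Z_i+U_i)_i)$, and this is at most $\sum_i\Ent(Z_i+U_i)-\Ent(Z_1,\dots,Z_n\mid\zeta)$.

We also use two standard facts. The entropy of a sum of $n$ independent copies of a random variable is a nondecreasing concave function of $n\ge0$~\cite{KV}. By Pinsker's inequality, two laws with relative entropy at most $t$ are within $\sqrt{t/2}$ in total variation.

\subsection{Geometric progressions}

\begin{lemma}[Cubes contain progressions]\label{lem:GP}
A multiplicative Hilbert cube of dimension $d\ge N^4$ contains a set $\{ah^j\colon j\in[2N]\}$, where $a\ne0$ and $h$ has order at least $N$.
\end{lemma}

\begin{proof}
Let $r=\lceil L^{1/2}\rceil$. At most $N^2$ elements of $\F_p^\times$ have order less than $N$. So a random $r$-element set of generators has a nonempty subproduct of order less than $N$ with probability at most $2^rN^2/(d-r)<1/2$. Among the remaining sets, at least $\binom dr/(2p)>r!(2N)^r$ have the same product. By the sunflower lemma~\cite{ER}, some $2N$ of these become disjoint after their common intersection is removed. The resulting sets are nonempty and have the same product $h$, of order at least $N$. Unions of them give the progression, with $a=a_0$.
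\end{proof}

\begin{lemma}\label{lem:Kon}
Let $U=\lceil L^4\rceil$. If $z\in\F_p^\times$ has order greater than $L^3$, then $\spn{z^{[U]}}{L^{10}}=\F_p$.
\end{lemma}

\begin{proof}
Let $n=\lceil2L\rceil$. We claim that for each $x\ne0$ there is $u\in[U]$ such that $xz^u/p$ is at distance at least $1/n$ from the integers. Otherwise there are integers $b_u\equiv xz^u$ with $|b_u|<p/n$ for all $u\in[U]$. Since $2^n>p$, there is a monic polynomial $P$ of degree less than $n$, with coefficients $0,\pm1$ and $P(0)\ne0$, such that $P(z)=0$ in $\F_p$. The $b_u$ satisfy the recurrence defined by $P$ modulo $p$, hence exactly. Extend the sequence by this recurrence, and let $f\in\Z[X]$ be its minimal polynomial. Then $f\mid P$, and $f(z)=0$ in $\F_p$.

For a complex root $\alpha$ of $f$, write $f/(X-\alpha)=\sum q_kX^k$ and $c_u=\sum q_kb_{u+k}$. Then $c_u=\alpha^uc_0$, and $c_0\ne0$ by minimality. The roots of $P$ have modulus less than $2$. So for $u\le U-n$, all conjugates of the algebraic integer $c_u$ have modulus at most $3^np\le6^n$. Taking the norm of $c_0$ gives $|c_0|\ge6^{-n(n-1)}$, whence $|\alpha|^{U-n}\le6^{n^2}$. The logarithmic Mahler measure of $f$ is therefore $O(1/L)$. By Dobrowolski's theorem~\cite{Dob}, a nonzero algebraic integer of degree at most $n$ which is not a root of unity has logarithmic Mahler measure $\gg(\log n)^{-3}$. Hence $f$ is a product of cyclotomic polynomials, and $z$ has order at most $2n^2$. This contradiction proves the claim.

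Now let $\xi=\sum_{u\in[U]}t_uz^u$, where the $t_u$ are independent with binomial law $\mathrm{Bin}(U,1/2)$. By the claim, $|\E e_p(x\xi)|\le\cos(\pi/n)^U<1/p$ for all $x\ne0$. By Fourier inversion $\xi$ takes every value in $\F_p$.
\end{proof}

\section{Sumsets of dense subsets of a progression}

The aim of this section is Proposition~\ref{prop:sumset}. The following lemma turns a weak covering property into exact containment in a short sumset.

\begin{lemma}\label{lem:mix}
Let $0<\lambda<1$ and $\eta>0$. Let $B$ and $D_v$ $(v\in T)$ be nonempty subsets of $\F_p$, where $T$ is finite. Suppose that for each $v$, the set $B$ is covered by at most $e^{-\eta}|B|^\lambda$ translates of $D_v$. Then there is a random variable $y\in B$ with $\Ent(y)\ge\eta$ and the following property. If $y'$ is a copy of $y$, if $v_1,\dots,v_r$ are uniform on $T$, and if all these variables are independent, then
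$$ \Prob\Big(y-y'\notin\sum_{l=1}^r(D_{v_l}-D_{v_l})\Big)\le(\lambda^rL)^{1/2}. $$
\end{lemma}

\begin{proof}
For $b\in B$, let $c_v(b)$ be one of the translates in the covering that contains $b$. Choose the law $\nu$ of $y\in B$ to minimize $\E_v\Ent(c_v(y))-\lambda\Ent(y)$. Comparison with the uniform law shows that the minimum is at most $-\eta$, so $\Ent(y)\ge\eta$. Let $\omega$ be any random variable coupled with $y$. Comparing $\nu$ with the conditional laws of $y$ given $\omega$, and averaging, we get
\begin{equation}\label{eq:contract}
\E_v\Inf(c_v(y);\omega)\le\lambda\Inf(y;\omega).
\end{equation}

Let $y_0$ have law $\nu$, and for $l=1,\dots,r$ sample $y_l$ from $\nu$ conditioned on $c_{v_l}(y_l)=c_{v_l}(y_{l-1})$. Then $y_{l-1}-y_l\in D_{v_l}-D_{v_l}$, and $y_l$ has law $\nu$ given $v_1,\dots,v_r$. By data processing and~\eqref{eq:contract},
$$ \Inf(y_l;y_0\mid v_1,\dots,v_l)\le\lambda\Inf(y_{l-1};y_0\mid v_1,\dots,v_{l-1}). $$
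Hence $\Inf(y_r;y_0\mid v_1,\dots,v_r)\le\lambda^rL$. By Pinsker's inequality, the laws of $(v_1,\dots,v_r,y_0,y_r)$ and $(v_1,\dots,v_r,y,y')$ are within $(\lambda^rL)^{1/2}$ of each other.
\end{proof}

We first show that a sumset which is not almost everything can be made much smaller at a small cost in density. We write $h^SV$ for the product set of $h^S$ and $V$.

\begin{proposition}\label{prop:drop}
Fix $\delta>0$. Let $V\subset\F_p^\times$ be nonempty, and let $S$ be $\kappa$-dense, where $L^{-\eps/3}\le\kappa\le L^{-\eps/8}$. Suppose that $\log|\spn{h^SV}{L^{20}}|\le M\le(1-\delta)L$. Then $S$ has an $L^{\eps/100}\kappa$-dense subset $S'$ with
$$ \log|\spn{h^{S'}V}{2L}|\le M/(\log L)^{10}. $$
\end{proposition}

\begin{proof}
Suppose that there is no such subset.

\emph{Step 1: almost invariant sets.} Put $w=(\log\log L)^{1/2}$ and
$$ \psi(x)=\frac{x\log L}{wL}+(\log L)^{1/4}\log x. $$
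This increasing function varies by at most $2\log L/w$ on $[M/(\log L)^{10},M]$. Let
$$ t_0=\lceil4\log L/w\rceil,\qquad n_t=2^{t_0-t}\lceil2L\rceil,\qquad Q=4\lceil L^{10}\rceil. $$
For $0\le t\le t_0$, let $u_t$ be the minimum of
$$ \psi\big(\log|\spn{h^{S'}V}{n_t}|\big)+\psi\big(\log|\spn{h^{S'}V}{Qn_t}|\big) $$
over all $3^t\kappa$-dense $S'\subset S$. Since $3^{t_0}=L^{o(1)}$, the arguments of $\psi$ lie in the above range. So $u_{t+1}\ge u_t-1$ for some $t<t_0$. Let $S_*$ attain $u_t$, let $T$ be the set of popular integers for $S_*$, and put
$$ B=\spn{h^{S_*}V}{n_{t+1}},\qquad B'=QB,\qquad x=\log|2B|. $$
Note that $x\ge\log|S_*|\ge L^{1/2}$, that $0\in T$, and that $|T|\ge N^{1-L^{-\eps/10}}$.

For $v\in T$, the set $B_v=\spn{h^{S_*\cap(S_*-v)}V}{n_{t+1}}$ lies in $B\cap(h^{-v}\cdot B)$. In passing from $(2B,2B')$ to $(B_v,QB_v)$, neither $\psi$-term increases, and their sum decreases by at most $1$. So each decreases by at most $1$, which gives
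$$ \log\frac{|2B|}{|B_v|}\le\Delta:=\frac x{(\log L)^{1/4}},\qquad\log\frac{|2B'|}{|QB_v|}\le\Delta':=\frac{wL}{\log L}. $$
For $u\in\F_p^\times$, let $\rho(u)=\log(|B+u\cdot B|/|B|)$, and define $\rho'$ in the same way from $B'$. As $B=-B$, we have $\rho(u^{-1})=\rho(u)$, and the triangle inequality gives $\rho(uu')\le\rho(u)+\rho(u')$. It also gives $|B+h^{-v}\cdot B|\le|2B|^2/|B_v|$. The same statements hold for $B'$. Therefore
$$ \rho(h^v)\le2\Delta,\qquad\rho'(h^v)\le2\Delta'\qquad(v\in T). $$

\emph{Step 2: a progression of multipliers.} Let $R_0=\lceil L^{\eps/20}\rceil$, $b=\lceil400/\eps\rceil$ and $R=R_0^b\ge L^{20}$. Let $\Gamma=\{iR_0^l\colon1\le i<R_0,\ l\in[b]\}$, so that $|\Gamma|\ll L^{\eps/20}$. The map $(t_c)_{c\in\Gamma}\mapsto(t_c-ct_1)_{c\ne1}$ on $T^\Gamma$ has a fibre of size at least
$$ |T|^{|\Gamma|}/(4RN)^{|\Gamma|-1}\ge N^{1-o(1)}. $$
The members of a fibre have distinct coordinates $t_1$. Subtracting one member from the others, we find $N^{1-o(1)}$ integers $j$, in an interval of length $2N$, with $cj\in T-T$ for all $c\in\Gamma$. They give $N^{1-o(1)}$ distinct elements $h^j$, so one of these, say $z$, has order greater than $L^3$. Expanding $s$ in base $R_0$, we obtain
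\begin{equation}\label{eq:rho}
\rho(z^s)\le4b\Delta,\qquad\rho'(z^s)\le4b\Delta'\qquad(s\in[R]).
\end{equation}

\emph{Step 3: the contradiction.} By the covering lemma, $B$ is covered by at most $e^{4b\Delta}$ translates of $z^{-s}\cdot(2B)$ for each $s\in[R]$. Since $\log|B|\ge x/2$, Lemma~\ref{lem:mix} applies with $\lambda=(\log L)^{-1/8}$ and $\eta=10$. Take $r=\lceil400\log L/\log\log L\rceil$. For independent uniform $s_1,\dots,s_r\in[R]$, the relation
\begin{equation}\label{eq:chain}
y-y'\in\sum_{l=1}^rz^{-s_l}\cdot(4B)
\end{equation}
then fails with probability at most $L^{-24}$. Let $U=\lceil L^4\rceil$. Outside an event of probability at most $rU/R+UL^{-24}$, the relation~\eqref{eq:chain} holds for all the tuples $(s_1+u,\dots,s_r+u)$ with $u\in[U]$. Also $\Prob(y\ne y')\ge1/L$, by~\eqref{eq:fano} applied to the most likely value of $y$. So there are $s_1,\dots,s_r\in[R]$ and $y_*\ne0$ with
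$$ y_*z^u\in\sum_{l=1}^rz^{-s_l}\cdot(4B)\qquad(u\in[U]). $$
By Lemma~\ref{lem:Kon}, $\F_p=\sum_lz^{-s_l}\cdot B'$. Now~\eqref{eq:rho} and the Pl\"unnecke--Ruzsa inequality give
$$ L\le\log|B'|+4br\Delta'\le(1-\delta)L+O(L/w), $$
which is false for large $p$.
\end{proof}

Iterating Proposition~\ref{prop:drop} would exhaust the density too early. Instead we use it twice, the second time with a large set $V$.

\begin{proposition}[Dense subsets have large sumsets]\label{prop:sumset}
Fix $\delta>0$. If $S$ is $L^{-\eps/3}$-dense, then $|\spn{h^S}{L^{20}}|\ge p^{1-\delta}$.
\end{proposition}

\begin{proof}
Suppose not, and put $\kappa=L^{-\eps/3+\eps/100}$. Proposition~\ref{prop:drop} with $V=\{1\}$ gives a $\kappa$-dense set $S_0$ with $\log|\spn{h^{S_0}}{2L}|\le L/(\log L)^{10}$. Let
$$ k=\lceil3^{10/\eps}\rceil,\qquad t_0=\lceil\log L/\log k\rceil,\qquad n_t=2^{4k(t_0-t)}\lceil2L\rceil. $$
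Then $3^{t_0}\le3L^{\eps/10}$ and $n_0=L^{O(1)}$. For $0\le t\le t_0$, let $u_t$ be the minimum of $\log|\spn{h^{S'}}{n_t}|$ over all $3^t\kappa$-dense $S'\subset S_0$. Using~\eqref{eq:growth} for the upper bound, we have
$$ L^{1/2}\le u_t\ll L/(\log L)^9. $$
As $k^{t_0}\ge L$, there is $t<t_0$ with $u_{t+1}\ge u_t/k$. Put $x=u_t$, let $S_*$ attain this minimum, and let $T$ be the set of popular integers for $S_*$.

By the pigeonhole principle, one of the sets $B=\spn{h^{S_*}}{2^in_{t+1}}$ with $i\in[4k]$ satisfies $|2B|\le e^{x/(4k)}|B|$. We also have $|B|\le e^x$. For $v\in T$, the set $B\cap(h^{-v}\cdot B)$ has size at least $e^{u_{t+1}}\ge e^{x/k}$. Applying the covering lemma with this intersection, we cover $B$ by at most
$$ e^{-3x/(4k)}|B|\le e^{-x/(2k)}|B|^{1-1/(4k)} $$
translates of $h^{-v}\cdot(2B)$. Apply Lemma~\ref{lem:mix} with $\lambda=1-1/(4k)$, $\eta=x/(2k)$ and $r=\lceil100k\log L\rceil$, so that the failure probability is at most $L^{-12}$.

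Let $G$ be the set of elements that lie in $\sum_lh^{-v_l}\cdot(4B)$ for all but a proportion at most $L^{-6}$ of the tuples $(v_1,\dots,v_r)\in T^r$. Then $\Prob(y-y'\notin G)\le L^{-6}$. Since $\Ent(y-y')\ge\eta$, inequality~\eqref{eq:fano} gives $\log|G|\ge\eta-1$. A maximal dissociated subset $V$ of $G$ thus satisfies $x\ll|V|<2L$. By a union bound, at least half of the tuples in $T^r$ satisfy
$$ V\subset\sum_{l=1}^rh^{-v_l}\cdot(4B). $$

At least $|T|^r/(2(4N)^{r-1})$ of these tuples have the same differences $e_l=v_1-v_l$. Their first coordinates are distinct, and at least half of them lie among $N$ consecutive integers. Since $r3^t\kappa\le L^{-\eps/5}$, we obtain an $L^{-\eps/8}$-dense set $S_1$ with
$$ h^{S_1}V\subset\sum_{l=1}^rh^{e_l}\cdot(4B). $$
By~\eqref{eq:growth},
$$ \log|\spn{h^{S_1}V}{L^{20}}|\le r\log|\spn{h^{S_*}}{4L^{20}n_0}|\ll(\log L)^2x. $$
So Proposition~\ref{prop:drop} applies with $M=(\log L)^3x\le L/2$. It gives a nonempty set $S_2$ with $\log|\spn{h^{S_2}V}{2L}|\le x/(\log L)^7$. But this sumset contains a dilate of the set of subset sums of $V$, so the logarithm of its size is at least $|V|\log2\gg x$. This is a contradiction.
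\end{proof}

\section{Random linear combinations}

For a random vector $\theta=(\theta_1,\dots,\theta_k)\in\F_p^k$ and an integer $s\ge0$, we write
$$ Y_s(\theta)=a_1\theta_1+\dots+a_k\theta_k, $$
where the $a_l$ have law $\mathrm{Bin}(2^s,1/2)$ and are independent of each other and of everything else. The sum of two such combinations, with the same $\theta$ and independent coefficients, is a version of $Y_{s+1}(\theta)$.

\begin{proposition}[Short combinations have nearly full entropy]\label{prop:entropy}
Fix $0<\delta<1$ and let $\ell=\lceil2000\delta^{-1}\log L\rceil$. Let $k\ge L^{1/2-\eps/2}$, and let $\theta$ be a random element of $(h^{[N]})^k$ with $\Ent(\theta)\ge k\log N-L$. Then $\Ent(Y_s(\theta))>(1-\delta)L$ for some $\ell\le s<2\ell$.
\end{proposition}

\begin{proof}
Suppose not. We consider pairs $(\theta,\omega)$, where $\omega$ is an arbitrary random variable and $\theta$ is a random vector, of some length $k$, whose $l$th coordinate lies in $\sigma_l\cdot h^{[N]}$ for a fixed sign $\sigma_l$. Put
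$$ \Psi(\theta,\omega)=\frac1\ell\sum_{\ell\le s<2\ell}\Ent(Y_s(\theta)\mid\omega),\qquad K(\theta,\omega)=\log N-\frac{\Ent(\theta\mid\omega)}k. $$
We start with constant $\omega$, so that $\Psi\le(1-\delta)L$ and $K\le L/k$.

\emph{Step 1: doubling the length.} We show that $k$ can be doubled while $\Psi$ increases by at most $4L/\ell$ and $K$ increases by at most $\ell^2L/k$.

Let $\mathbf Y_1,\mathbf Y_2,\dots$ be versions of the vector $(Y_s(\theta))_{\ell\le s<2\ell}$, all with the same $\theta$ and with independent coefficients. Let $\omega_i=(\omega,\mathbf Y_1,\dots,\mathbf Y_i)$. The numbers $\Psi(\theta,\omega_i)\in[0,L]$ are nonincreasing, so for some $0\le i<\ell$,
\begin{equation}\label{eq:pin}
\Psi(\theta,\omega_i)-\Psi(\theta,\omega_{i+1})\le L/\ell.
\end{equation}
Let $\theta'$ be a conditionally independent copy of $\theta$ given $\omega_{i+1}$. The new pair is $((\theta,-\theta'),\omega_i)$. The bound for $K$ holds because
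$$ \Ent(\theta,\theta'\mid\omega_i)\ge2\Ent(\theta\mid\omega_{i+1})\ge2\Ent(\theta\mid\omega)-2\ell^2L. $$

Write $H_s=\Ent(Y_s(\theta)\mid\omega_i)$. Fix $s$, let $Y=Y_s(\theta)$ and $Y'=Y_s(\theta')$ have fresh coefficients, and let $Z$ be the coordinate of $\mathbf Y_{i+1}$ with index $s$. Since $(\theta,\omega_{i+1})$ and $(\theta',\omega_{i+1})$ have the same law, both $Y+Z$ and $Y'+Z$ have entropy $H_{s+1}$ given $\omega_i$. So~\eqref{eq:triangle} gives
$$ \Ent(Y-Y'\mid\omega_i)\le H_s+2(H_{s+1}-H_s)+\Inf(Z;Y,Y'\mid\omega_i). $$
By conditional independence, the last term is at most
$$ \Ent(Y,Y'\mid\omega_i)-\Ent(Y,Y'\mid\omega_{i+1})\le2\big(\Ent(Y\mid\omega_i)-\Ent(Y\mid\omega_{i+1})\big). $$
Average over $s$. The terms $2(H_{s+1}-H_s)$ telescope and contribute at most $2L/\ell$. The information terms contribute at most $2L/\ell$ by~\eqref{eq:pin}. This proves the bound for $\Psi$.

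After at most $150\log L$ doublings, we reach a pair with
$$ k\ge L^{100},\qquad\Psi\le(1-\delta/2)L,\qquad K\le K_0:=3\ell^2L^{1/2+\eps/2}. $$

\emph{Step 2: a dense set with a small sumset.} For this pair, fix $s\ge\ell$ such that $Y=Y_s(\theta)$ has $\Ent(Y\mid\omega)\le(1-\delta/2)L$. Let $l$ be an independent uniform index, and let $\omega'=(\omega,l,\theta_1,\dots,\theta_{l-1})$. By the chain rule,
$$ \Inf(Y;\theta_l\mid\omega')\le L/k,\qquad\log N-\Ent(\theta_l\mid\omega')\le K_0. $$
By Markov's inequality there is a value of $\omega'$ such that, after conditioning on it,
$$ \Ent(Y)\le(1-\delta/4)L,\qquad\Inf(Y;\theta_l)\le L^{-98},\qquad\Ent(\theta_l)\ge\log N-10K_0/\delta. $$
Indeed, the first condition has probability at least $\delta/4$, while the other two fail with probability at most $1/L$ and $\delta/10$. We keep this conditioning, which does not affect the coefficients of $Y$.

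Let $\nu$ be the law of $Y$, and let $\nu_j$ be its law given $\theta_l=\sigma_lh^j$, when this event has positive probability. Let $S$ be the set of such $j\in[N]$ for which $\nu_j$ is within $L^{-40}$ of $\nu$ in total variation. By Pinsker's inequality, $\Prob(\theta_l\notin\sigma_l\cdot h^S)\le L^{-18}$. So~\eqref{eq:fano} gives $\log|S|\ge\log N-10K_0/\delta-1$, and $S$ is $L^{-\eps/3}$-dense.

The laws of $a_l$ and $a_l+1$ are within $2^{-s/2}\le L^{-40}$ of each other. Thus translation by $h^j$ moves $\nu_j$ by at most $L^{-40}$, and for $j\in S$ it moves $\nu$ by at most $3L^{-40}$. Consequently translation by any $y\in\spn{h^S}{L^{20}}$ moves $\nu$ by at most $3L^{-20}$.

Let $A=\{y\colon\nu(y)\ge p^{-1+\delta/8}\}$, so that $|A|\le p^{1-\delta/8}$. From $\Ent(Y)\ge(1-\nu(A))(1-\delta/8)L$ we get $\nu(A)\ge\delta/8$. Hence $\nu(A+y)\ge\delta/10$ for all $y\in\spn{h^S}{L^{20}}$. Since $\sum_{y\in\F_p}\nu(A+y)=|A|$, we conclude that $|\spn{h^S}{L^{20}}|\le10\delta^{-1}p^{1-\delta/8}$. This contradicts Proposition~\ref{prop:sumset} with $\delta/10$ in place of $\delta$.
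\end{proof}

The next lemma inserts integer coefficients into a sum of nearly independent terms. Recall that $m=\lfloor L^{1/2-\eps/4}\rfloor$.

\begin{lemma}\label{lem:dilate}
Let $\xi_1,\dots,\xi_m$ be exchangeable, with total correlation at most $E:=L^{1-\eps/3}$. Let $W_l=W(\xi_l)\in\F_p$ for some function $W$, and suppose that $\Ent(W_1+\dots+W_m)\le D$. Then there is $L^{1/2-\eps/3}\le k\le m$ with the following property. Let $\zeta$ consist of $\xi_1,\dots,\xi_k$ and of a variable independent of $(\xi_1,\dots,\xi_m)$. If $A\ge2$ and $c_1,\dots,c_k$ are integer-valued functions of $\zeta$ with $|c_l|\le A$, then
$$ \Ent(c_1W_1+\dots+c_kW_k)\le D+O\big((D/\log L+E)\log A\big). $$
\end{lemma}

\begin{proof}
Put $\Delta=D/\log L+E$ and $F(k)=\Ent(W_1+\dots+W_k)$. By~\eqref{eq:mono}, $F(k)\le D+E$ for all $k\le m$. There are $\gg\log L$ integers $k\le m/3$ of the form $2^i\lceil L^{1/2-\eps/3}\rceil$ with $i\ge0$, so one of them satisfies $F(2k)\le F(k)+O(\Delta)$. Let $Z_0,Z_1,Z_2$ be the sums of the $W_l$ over the first three blocks of $k$ indices. Then $\TC(\zeta,Z_1,Z_2)\le E$. For a function $U$ of $\zeta$, put
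$$ q(U)=\Ent(Z_1+U)-F(k)=\Ent(Z_2+U)-F(k). $$
We claim that for all such $U,U'$,
\begin{equation}\label{eq:q}
q(U+U')\le q(U)+q(U')+O(\Delta),\qquad q(tU)\le q(U)+O(\Delta)\quad(t=2,-1).
\end{equation}

The first bound follows from~\eqref{eq:mono} and~\eqref{eq:smooth}, since
$$ \Ent(Z_1+U+U')\le\Ent(Z_1+U+Z_2+U')+E\le F(2k)+q(U)+q(U')+2E. $$
In the same way,
$$ \Ent(Z_1+tU)\le\Ent(Z_1+t(Z_2+U))+E\le\Ent(Z_1+tZ_2)+q(U)+2E. $$
It remains to see that $\Ent(Z_1+tZ_2)\le F(k)+O(\Delta)$. For $t=2$, use exchangeability and the first bound with $U=U'=Z_0$. For $t=-1$, use~\eqref{eq:triangle} with $Z=Z_0$. This proves~\eqref{eq:q}.

Now let $U=\sum_{l\in\Lambda}W_l$, where $\Lambda\subset\{1,\dots,k\}$ is a function of $\zeta$. Conditioning on $\Lambda$ increases the total correlation of the $\xi_l$ by at most $\Ent(\Lambda)\le k\le E$ on average. Given $\Lambda$, the variables $Z_1+U$ and $Z_0-U$ depend on disjoint groups of the $\xi_l$. So~\eqref{eq:mono} gives $\Ent(Z_1+U\mid\Lambda)\le F(2k)+2E$, and hence $q(U)\le O(\Delta)$.

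Expanding the $|c_l|$ in binary, we write $\sum c_lW_l$ as a difference of two expressions $U_0+2(U_1+2(U_2+\cdots))$, each involving $O(\log A)$ sums $U_i$ of this kind. By~\eqref{eq:q}, $q(\sum c_lW_l)\le O(\Delta\log A)$. A final application of~\eqref{eq:mono} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Define the large spectrum $\Sigma$ of the progression $h^{[N]}$ by
$$ \phi(x)=\frac1N\sum_{j\in[N]}e_p(xh^j),\qquad\tau=\exp(-L^{1/2-\eps/5}),\qquad\Sigma=\{x\in\F_p\colon|\phi(x)|\ge\tau\}. $$

\begin{proposition}[The large spectrum is small]\label{prop:spec}
There is $0<\delta_0<1$, depending only on $\eps$, such that $|\Sigma|\le p^{1-\delta_0}$.
\end{proposition}

\begin{proof}
Suppose that $|\Sigma|>p^{1-\delta_0}$. Let $\nu$ be the law of $\theta_1+\dots+\theta_m$, where the $\theta_l$ are independent and uniform on $h^{[N]}$. Let $B=\{y\colon\nu(y)\ge p^{-2\delta_0}\}$, so that $|B|\le p^{2\delta_0}$. By Parseval's identity,
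$$ \sum_{x\in\F_p}\Big|\sum_{y\notin B}\nu(y)e_p(xy)\Big|^2\le p^{1-2\delta_0}. $$
So the inner sum has modulus at most $p^{-\delta_0/2}$ for some $x\in\Sigma$. The corresponding sum over all $y$ is $\phi(x)^m$. Since $m\log(1/\tau)\le L^{1-9\eps/20}$, we get
$$ \nu(B)\ge\tau^m-p^{-\delta_0/2}\ge\exp(-L^{1-\eps/3}). $$

Condition on $\theta_1+\dots+\theta_m\in B$. The $\theta_l$ remain exchangeable, and their joint entropy is at least $m\log N-L^{1-\eps/3}$. So Lemma~\ref{lem:dilate} applies with $D=2\delta_0L$. For the resulting $k$, the vector $\theta=(\theta_1,\dots,\theta_k)$ has entropy at least $k\log N-L$. Moreover, for all $s<2\lceil4000\log L\rceil$,
$$ \Ent(Y_s(\theta))\ll\delta_0L+L^{1-\eps/3}\log L, $$
with an implied constant independent of $\delta_0$. For small enough $\delta_0$ this contradicts Proposition~\ref{prop:entropy} with $\delta=1/2$.
\end{proof}

\begin{proposition}\label{prop:orbit}
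There is $C>0$, depending only on $\eps$, such that for every integer $2\le g\le L^{\eps/20}$ and every $a\in\F_p^\times$, the set
$$ \{ag^ih^j\colon1\le g^i\le L^C,\ j\in[2N]\} $$
meets every interval $I$ of length at least $\eps p$.
\end{proposition}

\begin{proof}
Let $\ell$ be as in Proposition~\ref{prop:entropy} with $\delta=\delta_0/4$. Choose $C$ so that $4^\ell\le L^C$, and let $J\ll\log L$ be the least integer with $g^J>4^\ell$. Suppose that $ag^ih^j\notin I$ for all $i\in[J]$ and $j\in[2N]$.

\emph{Step 1: a sum with deficient entropy.} Take a continuous real function on $\mathbb R/\Z$ with mean zero that equals $2$ outside an arc of length $\eps/2$. Approximating it by a Fej\'er mean and translating, we obtain a real-valued function
$$ \Phi(y)=\sum_{1\le|r|\le r_0}\gamma_re_p(ry) $$
with $\Phi\ge1$ outside $I$, where $r_0$ and $C_0=\sum_r|\gamma_r|$ depend only on $\eps$.

Let $X_l=g^{i_l}h^{j_l}$ for $1\le l\le m$, where the pairs $(i_l,j_l)$ are independent and uniform on $[J]\times[N]$. For every outcome,
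$$ 1\le\frac1N\sum_{j\in[N]}\prod_{l=1}^m\Phi(aX_lh^j)=\sum_{r_1,\dots,r_m}\gamma_{r_1}\cdots\gamma_{r_m}\,\phi\Big(a\sum_lr_lX_l\Big). $$
Since $C_0^{-m}\ge\tau$, there are integers $1\le|r_l|\le r_0$ with $a\sum_lr_lX_l\in\Sigma$. Choose $(r_1,\dots,r_m)$ uniformly among all such vectors. The triples $\xi_l=(i_l,j_l,r_l)$ are then exchangeable, with total correlation at most $m\log(2r_0)$. By Proposition~\ref{prop:spec}, $\Ent(\sum_lr_lX_l)\le(1-\delta_0)L$. Lemma~\ref{lem:dilate}, with $W_l=r_lX_l$ and $c_l=r_0!/r_l$, gives $k\ge L^{1/2-\eps/3}$ such that
\begin{equation}\label{eq:deficient}
\Ent(X_1+\dots+X_k)\le(1-\delta_0+o(1))L.
\end{equation}
No conditioning has taken place, so the $X_l$ in~\eqref{eq:deficient} are independent.

\emph{Step 2: using the dilates as digits.} Let $k'=\lceil L^{1/2-\eps/2}\rceil$ and $M=\lceil gJ\log L\rceil$. For $i\in[J]$ and $1\le c<g$, let $Z_{i,c}$ be a sum of $Mk'$ uniform elements of $g^i\cdot h^{[N]}$, with all these elements independent. Let $Z=\sum_{i,c}Z_{i,c}$. With probability $1-o(1)$, every $i\in[J]$ occurs at least $k/(2J)\ge gMk'$ times among $i_1,\dots,i_k$. Conditioning on $i_1,\dots,i_k$ and discarding surplus terms, we deduce from~\eqref{eq:deficient} that
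$$ \Ent(Z)\le(1-\delta_0+o(1))L. $$

Let $\theta$ be uniform on $(h^{[N]})^{k'}$ and independent of the $Z_{i,c}$. Fix integers $0\le a_l\le4^\ell$. Then $\sum_la_l\theta_l=\sum_{i,c}U_{i,c}$, where $U_{i,c}$ is the sum of $g^i\theta_l$ over those $l$ for which the $i$th base $g$ digit of $a_l$ is at least $c$. Each $U_{i,c}$ is a sum of at most $k'$ independent uniform elements of $g^i\cdot h^{[N]}$. By concavity,
$$ \Ent(Z_{i,c}+U_{i,c})-\Ent(Z_{i,c})\le\Ent(Z_{i,c})/M\le L/M. $$
Now~\eqref{eq:mono} and~\eqref{eq:smooth}, with $\zeta=\theta$, give
$$ \Ent\Big(\sum_la_l\theta_l\Big)\le\Ent(Z)+gJL/M\le(1-\delta_0+o(1))L. $$
For $s<2\ell$, the coefficients of $Y_s(\theta)$ have joint entropy $O(k'\ell)=o(L)$. Hence $\Ent(Y_s(\theta))\le(1-\delta_0+o(1))L$ for all such $s$. This contradicts Proposition~\ref{prop:entropy}.
\end{proof}

To deduce Theorem~\ref{thm:main}, we use the preceding results with $\eps/2$ in place of $\eps$, so that now $N=\lceil\exp(L^{1/2+\eps/2})\rceil$. If $d>\exp(L^{1/2+\eps})$, then $d\ge N^4$. By Lemma~\ref{lem:GP}, $H$ contains a progression $\{ah^j\colon j\in[2N]\}$ with $h$ of order at least $N$. By Proposition~\ref{prop:orbit}, some $g^i\cdot H$ with $1\le g^i\le L^C$ meets $I$, contrary to the hypothesis. \qed

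\section{Proof of Theorem~\ref{thm:most}}

Again we work with $\eps/2$, and we take a progression $\{ah^j\colon j\in[N]\}\subset H$ from Lemma~\ref{lem:GP}. Put $\beta=\exp(-L^{1/3})$, and suppose that $u\cdot H$ misses an interval of length at least $\beta p$. The Erd\H os--Tur\'an inequality, in the form of~\cite[Corollary 2.7]{AS}, gives an integer $1\le r\le10/\beta$ with $|\phi(rua)|\gg\beta^2$. Thus $rua\in\Sigma$. By Proposition~\ref{prop:spec}, the number of such $u$ is at most $10\beta^{-1}p^{1-\delta_0}\le p^{1-\delta_0/2}$. \qed

\end{document}
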